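\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cL}{\mathcal L}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Crossing formulas for the Ising model with free b.c.]{Exact crossing formulas for the Ising model with free boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the scaling limit of spin crossing probabilities in the critical planar Ising model with free boundary conditions. Benoist, Duminil-Copin and Hongler \cite{BDH} showed that this limit exists and is conformally invariant, without identifying it. Our formula proves the differential equation predicted by Lapalme and Saint-Aubin \cite{LS} and singles out the relevant solution. We also obtain the analogue of Watts' formula and the expected number of crossing clusters. The proofs use two explicit martingales of SLE$(3,\frac{-3}2,\frac{-3}2)$.
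\end{abstract}

\maketitle

\section{Introduction}

\subsection{Definition of the model and of crossing events}

Let $\Omega\subset\mathbb C$ be a Jordan domain, and let $\Omega^\delta$ be the connected component of the graph $\Omega\cap\delta\mathbb Z^2$ closest to a fixed interior point. The critical Ising model with free boundary conditions is the probability measure on $\{-1,1\}^{\Omega^\delta}$ given by
$$
\mu^\delta(\sigma)\propto\exp\Big(\beta_c\sum_{x\sim y}\sigma_x\sigma_y\Big),\qquad\beta_c=\tfrac12\ln(1+\sqrt2),
$$
the sum being over the edges of $\Omega^\delta$. A \emph{cluster} is a connected component of vertices with equal spins. If diagonal neighbors are also regarded as adjacent, we speak of \emph{$\star$-clusters}.

Four boundary points $a,b,c,d$ in clockwise order turn $\Omega$ into a \emph{topological rectangle}, with sides $[ab]$, $[bc]$, $[cd]$, $[da]$. We use the same notation for the corresponding parts of the boundary of $\Omega^\delta$. The event that some cluster of plusses touches both $[ab]$ and $[cd]$ is written $[ab]\leftrightsquigarrow[cd]$. The \emph{cross-ratio} of the rectangle is the number $\lambda\in(0,1)$ for which a conformal map onto the upper half-plane $\mathbb H$ sends $(b,a,d,c)$ to $(0,\lambda,1,\infty)$. It is small when crossing is difficult.

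Throughout, $u=\lambda(1-\lambda)$ and $u'=1-2\lambda$. With $B$ the Euler beta function, set
$$
B_1=B(\tfrac13,\tfrac13),\qquad B_2=B(\tfrac23,\tfrac23),\qquad C=\frac1{B(\frac12,\frac14)^2B_2}.
$$
Note that $B_1B_2=2\sqrt3\,\pi$. We will also need the two distribution functions
$$
J_1(\lambda)=\frac1{B_1}\int_0^\lambda\frac{\dd x}{(x(1-x))^{2/3}},\qquad J_2(\lambda)=\frac1{B_2}\int_0^\lambda\frac{\dd x}{(x(1-x))^{1/3}}.
$$

\subsection{Main results}

Our first theorem is the counterpart of Cardy's formula for this model.

\begin{thm}\label{thm:main}
For every topological rectangle with cross-ratio $\lambda$, the probability $\mu^\delta([ab]\leftrightsquigarrow[cd])$ converges, as $\delta\to0$, to
\begin{equation}\label{eq:f}
f(\lambda)=C\int_0^\lambda\frac{\dd x}{(x(1-x))^{5/6}}\int_0^x\!\!\int_x^1\frac{(t-s)^{3/2}\,\dd t\,\dd s}{\sqrt{s(1-s)(x-s)}\,\sqrt{t(1-t)(t-x)}}.
\end{equation}
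The same holds for crossings by $\star$-clusters.
\end{thm}

For critical percolation, the corresponding limit is $J_1(\lambda)$. This was predicted by Cardy \cite{Ca} and proved on the triangular lattice by Smirnov \cite{Sm}. For the Ising model with free boundary conditions, the question goes back to the simulations of Langlands, Lewis and Saint-Aubin \cite{LLS}. Building on work of Hongler and Kyt\"ol\"a \cite{HK}, Benoist, Duminil-Copin and Hongler \cite{BDH} proved that the limit exists and depends only on $\lambda$. They expressed it as a hitting probability of an SLE-type process. To our knowledge, that probability has not been evaluated since.

Formulas are known when the boundary spins are fixed instead. If they are $+$ on $[ab]\cup[cd]$ and $-$ on the other two sides, the limiting crossing probability is
\begin{equation}\label{eq:P}
P(\lambda)=\frac9{2B_2}\int_0^\lambda\frac{(x(1-x))^{2/3}}{(1-x+x^2)^2}\,\dd x=J_2(\lambda)-\frac{3u^{2/3}u'}{2B_2(1-u)};
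\end{equation}
see \cite{AS,BBK} for the prediction and \cite{Iz,PW} for proofs and extensions. (The two expressions agree, as one checks by differentiating.)

In the free case, the closest earlier work is that of Lapalme and Saint-Aubin \cite{LS}. From a singular vector of level six, they predicted that the limit solves
\begin{multline}\label{eq:LS}
u^5f^{(6)}+10u^4u'f^{(5)}+\tfrac16u^3(137-737u)f^{(4)}+\tfrac1{27}u^2u'(208-3595u)f'''\\
+\tfrac1{144}u(25141u^2-2986u-171)f''+\tfrac1{72}u'(686u^2+73u+25)f'=0.
\end{multline}
Their arguments did not determine the solution, so they fitted three parameters to simulations. Our second theorem proves their prediction. It also gives a much simpler equation, which relates free boundary conditions to fixed ones.

\begin{thm}\label{thm:ode}
The function $f$ satisfies \eqref{eq:LS}, as well as
\begin{equation}\label{eq:ode}
36u^2f''+24uu'f'+(1-u)f=(1-u)P.
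\end{equation}
Moreover, there is a function $\varphi$, holomorphic near $0$ with $\varphi(0)=1/(30B_2)$, such that
\begin{equation}\label{eq:exp}
f(\lambda)=3\pi^2C\,u^{1/6}\,{}_2F_1(\tfrac12,\tfrac12;1;\lambda)+\lambda^{5/3}\varphi(\lambda).
\end{equation}
\end{thm}

For a Euclidean rectangle whose sides $[ab]$ and $[cd]$ have length $1$ and are at distance $t$, formula \eqref{eq:exp} reads $f=A\,\eta(it)^2+O(e^{-5\pi t/3})$. Here $\eta$ is the Dedekind function and $A=2^{2/3}\,3\pi^2C=0.8323\ldots$

Both theorems come from a computation for the \emph{Continuous Dipolar Explorer} (CDE) of \cite{BDH}, that is, SLE$(3,\frac{-3}2,\frac{-3}2)$ with force points on either side of its starting point. Define
\begin{equation}\label{eq:fpm}
f_\pm(\lambda)=\int_0^\lambda\Big(2J_1(x)f'(x)+\big(J_2(x)-f(x)\big)J_1'(x)\Big)\dd x.
\end{equation}

\begin{thm}\label{thm:exit}
Let $\gamma$ be the {\rm CDE} from $a$ to $c$ in a topological rectangle with cross-ratio $\lambda$. Let $\tau$ be its hitting time of $[bc]\cup[cd]$, and let $\tau'$ be the time of its last visit to $\partial\Omega$ before $\tau$. Then
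$$
\mathbb P\big(\gamma_\tau\in[cd]\big)=f(\lambda),\qquad\mathbb P\big(\gamma_\tau\in[cd],\ \gamma_{\tau'}\in[ab]\big)=\tfrac12f_\pm(\lambda).
$$
\end{thm}

Once the curve has started there are six marked points, so the problem does not reduce to an ordinary differential equation as it does for percolation. We solve the six-point problem explicitly. The first solution is a Coulomb gas integral of the kind introduced by Dotsenko and Fateev \cite{DF}; see \cite{Du2,Ky} for the use of such integrals as SLE martingales. The second is obtained from the first by multiplying by $J_1$ and adding a correction. Other recent exact results in a similar spirit are those of Miller and Werner \cite{MWe}, who advocate solving the equations of SLE explorations directly, and of Cai \cite{Cai}. They concern different observables.

\subsection{Double crossings and number of clusters}

The second formula of Theorem~\ref{thm:exit} gives access to further quantities. Let $\mathcal N$ be the number of clusters of plusses touching both $[ab]$ and $[cd]$.

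\begin{thm}\label{thm:watts}
For every topological rectangle with cross-ratio $\lambda$,
\begin{align}
\lim_{\delta\to0}\mu^\delta\big([ab]\leftrightsquigarrow[cd]\text{ and }[bc]\leftrightsquigarrow[da]\big)&=f(\lambda)-f_\pm(\lambda),\label{eq:watts}\\
\lim_{\delta\to0}\mu^\delta(\mathcal N)&=f(\lambda)-\tfrac12f_\pm(\lambda)+\frac{\sqrt3}{8\pi}\ln\frac1{1-\lambda}.\label{eq:number}
\end{align}
\end{thm}

The percolation version of \eqref{eq:watts} was predicted by Watts \cite{Wa} and proved by Dub\'edat \cite{Du1}. Our reduction to clusters touching three sides is borrowed from \cite{Du1} and from Schramm's proof \cite{ShW}. The percolation version of \eqref{eq:number} is due to Cardy \cite{Ca2} and to Hongler and Smirnov \cite{HS}. For related predictions on Ising clusters in strips and annuli, see \cite{DJS}.

\begin{rem}
The table compares our formulas, evaluated from the first terms of their expansions in $e^{-\pi t}$, with the triangular-lattice measurements of \cite[Table 3]{LS}. Those have a stated accuracy of about $4\cdot10^{-4}$. The comparison plays no role in the proofs.
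\begin{center}
\begin{tabular}{c|cc|cc}
$1/t$&$f$&measured&$f-f_\pm$&measured\\\hline
0.1443&0.02212&0.02215&0.02212&0.02215\\
0.4330&0.2484&0.2483&0.2468&0.2468\\
0.6186&0.3573&0.3572&0.3436&0.3436\\
0.8660&0.4580&0.4580&0.3997&0.3997
\end{tabular}
\end{center}
\end{rem}

\subsection{Organization of the paper}

Section~\ref{sec:bg} collects the results that we quote. In Section~\ref{sec:obs} we construct two explicit observables and establish their properties. Theorem~\ref{thm:exit} is proved in Section~\ref{sec:exit}. We deduce Theorems~\ref{thm:main} and~\ref{thm:ode} in Section~\ref{sec:main}, and Theorem~\ref{thm:watts} in Section~\ref{sec:watts}. The letter $K$ denotes absolute constants, which may change from line to line.

\section{Two results on the Continuous Dipolar Explorer}\label{sec:bg}

\subsection{A result on the curve}

The CDE in $\mathbb H$ from $0$ to $\infty$ is the Loewner chain $\partial_tg_t(z)=2/(g_t(z)-U_t)$, $g_0(z)=z$, driven by the solution of
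\begin{equation}\label{eq:sde}
\begin{gathered}
\dd U_t=\sqrt3\,\dd W_t-\frac32\Big(\frac1{U_t-O^L_t}+\frac1{U_t-O^R_t}\Big)\dd t,\\
\dd O^L_t=\frac{2\,\dd t}{O^L_t-U_t},\qquad\dd O^R_t=\frac{2\,\dd t}{O^R_t-U_t}.
\end{gathered}
\end{equation}
Here $W$ is a standard Brownian motion, the three processes start from $0$, and $O^L\le U\le O^R$. In other domains the CDE is defined by conformal transport. The following facts are standard for SLE$(\kappa,\rho_1,\rho_2)$ with $\kappa<4$ and $-2<\rho_i<\kappa/2-2$; see \cite{MS} (in particular Section 2.2 and Theorem 1.3) and \cite{MWu}.

\begin{thm}\label{thm:sle}
Almost surely, \eqref{eq:sde} holds in integral form, and the set of times at which $U_t\in\{O^L_t,O^R_t\}$ has zero Lebesgue measure. The chain is generated by a continuous simple curve $\gamma$, which hits each of the two open half-lines at points arbitrarily close to $0$ and to $\infty$. A given point of $\mathbb R\setminus\{0\}$ is almost surely not hit.
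\end{thm}

The points $O^L_t$ and $O^R_t$ are the images under $g_t$ of the leftmost and rightmost real points of $\gamma[0,t]$. In particular, for $t>0$ we have $O^L_t<O^R_t$, and $U_t=O^L_t$ (resp.\ $U_t=O^R_t$) exactly when $\gamma_t$ lies on the negative (resp.\ positive) half-line.

\subsection{A result on convergence of explorers}

A discrete explorer from $a$ to $c$ is a non-self-crossing path on the dual lattice. Each of its edges has a plus spin or the exterior of the domain on its left, and a minus spin or the exterior on its right. The \emph{leftmost} and \emph{rightmost} explorers turn left, respectively right, whenever they have a choice.

\begin{thm}[{\cite[Theorem 4 and Lemma 16]{BDH}}]\label{thm:bdh}
Under $\mu^\delta$, the leftmost explorer converges in law to the {\rm CDE} from $a$ to $c$, for the uniform distance up to reparametrization. In a coupling and parametrization for which the convergence is almost sure and uniform, every time at which the limit curve is on the boundary is a limit of times at which the discrete curves are on the boundary. The same holds for the rightmost explorer.
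\end{thm}

\section{Definition and properties of the observables}\label{sec:obs}

\subsection{Definition of the observables}

Let $\mathcal X$ be the set of $(b,\ell,w,r,d)\in\mathbb R^5$ with $b\le\ell\le w\le r\le d$. The generator of $(g_t(b),O^L_t,U_t,O^R_t,g_t(d))$ is
$$
\cL=\frac32\partial_w^2-\frac32\Big(\frac1{w-\ell}+\frac1{w-r}\Big)\partial_w+\sum_{y\in\{b,\ell,r,d\}}\frac2{y-w}\,\partial_y.
$$
Write
$$
\Pi(s)=(s-b)(d-s),\qquad R(s)=(s-\ell)(s-r),\qquad\xi=\frac{w-b}{d-b}.
$$
For $b<\ell<r<d$ and a polynomial $p(s_1,s_2)$, set $\langle p\rangle=\int_b^\ell\int_r^dp\,\omega\,\dd s_2\,\dd s_1$, where
$$
\omega=C(d-b)^{1/2}\big(\Pi(\ell)\Pi(r)\big)^{1/4}(s_2-s_1)^{3/2}\prod_{i=1,2}R(s_i)^{-3/4}\Pi(s_i)^{-1/2}.
$$
We use three such integrals:
$$
m=\langle1\rangle,\qquad N=\Big\langle w+\frac{b+d}2-s_1-s_2\Big\rangle,\qquad Q=\big\langle(w-s_1)(s_2-w)\big\rangle.
$$
We often view $N$ and $Q$ as polynomials in $w$, with primes denoting $\partial_w$. Thus $(\partial_\ell Q)(\ell)$ means that we first differentiate in $\ell$ and then set $w=\ell$. The two observables are
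\begin{equation}\label{eq:FG}
F=\big((d-b)\Pi(w)\big)^{-1/3}Q,\qquad G=J_1(\xi)F+\frac3{B_1}N.
\end{equation}
They are translation invariant and homogeneous of degree one.

The substitution $s_1=b+(\ell-b)x_1$, $s_2=d-(d-r)x_2$ gives
\begin{equation}\label{eq:beta}
\langle p\rangle=\frac{\mathbb E[p\,\theta]}{B_2},\qquad\theta=\frac{(d-b)^{1/2}(d-\ell)^{1/4}(r-b)^{1/4}(s_2-s_1)^{3/2}}{(r-s_1)^{3/4}(d-s_1)^{1/2}(s_2-\ell)^{3/4}(s_2-b)^{1/2}},
\end{equation}
where $x_1,x_2$ are independent with law $\mathrm{Beta}(\frac12,\frac14)$. Every difference appearing in $\theta$ is at least $r-\ell$. Hence $m$, $N$ and $Q$ extend analytically to a neighborhood of $\{b\le\ell<r\le d\}$.

\subsection{The differential equations}

\begin{prop}\label{prop:pde}
In the interior of $\mathcal X$, we have $\cL F=\cL G=0$. Moreover, when $(b,d)=(-1,1)$ and $y\in\{\ell,r\}$,
\begin{align}
(\partial_yQ)(y)&=-\frac34Q'(y)-\frac{y\,Q(y)}{2\Pi(y)},\label{eq:A}\\
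(\partial_yN)(y)&=-\frac34m-\frac{Q(y)}{4\Pi(y)},\label{eq:B}\\
\Pi(\ell)\,\partial_\ell m+\Pi(r)\,\partial_rm&=\langle\ell+r-s_1-s_2\rangle.\label{eq:C}
\end{align}
\end{prop}

\begin{proof}
Replacing $[b,\ell]$ and $[r,d]$ by Pochhammer contours close to these intervals multiplies $\langle p\rangle$ by a nonzero constant. This extends $\langle p\rangle$ to rational $p$ with poles at $s_i\in\{b,\ell,r,d\}$. It also allows us to differentiate under the integral sign and to integrate by parts without boundary terms.

\medbreak\noindent\emph{The equation for $F$.}
For points $y_j$ with charges $\rho_j$, let
$$
Z=\prod_j(y_j-w)^{\rho_j/3}\prod_{j<k}(y_j-y_k)^{\rho_j\rho_k/6}.
$$
Direct differentiation, in which the cross terms cancel, gives
$$
\Big[\frac32\partial_w^2+\sum_j\Big(\frac2{y_j-w}\partial_{y_j}-\frac{\rho_j(\rho_j+1)}{6(y_j-w)^2}\Big)\Big]Z=0.
$$
Put charges $-\frac32$ at $\ell,r$, charges $-1$ at $b,d$, and charges $3$ at $s_1,s_2$. Let $Z_0$ be the product formed with $\ell$ and $r$ only. Up to a constant, $Z/Z_0$ is the integrand of $F$. The equations for $Z$ and $Z_0$ give
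$$
\cL\frac Z{Z_0}=-\sum_{i=1,2}\partial_{s_i}\Big(\frac2{s_i-w}\,\frac Z{Z_0}\Big),
$$
so that $\cL F=0$. Since $\Pi(w)^{1/3}\cL F$ is rational in $w$, it vanishes for all complex $w$. The vanishing of its residue at $w=y$ is \eqref{eq:A}.

\medbreak\noindent\emph{The identities \eqref{eq:B} and \eqref{eq:C}.}
Let $(b,d)=(-1,1)$, $e_1=s_1+s_2$ and $e_2=s_1s_2$. For $y\in\{\ell,r\}$, put
$$
\phi_y(s)=\frac{\Pi(y)}{s-y},\qquad S_y=\phi_y(s_1)+\phi_y(s_2),\qquad T_y=s_2\phi_y(s_1)+s_1\phi_y(s_2).
$$
Then
\begin{equation}\label{eq:dlog}
\Pi(y)\,\partial_y\ln\omega=\tfrac34S_y-\tfrac y2.
\end{equation}
For a rational function $\phi$ with no finite pole outside $\{\ell,r\}$, define
\begin{align*}
\dv[\phi]&=\omega^{-1}\Big(\partial_{s_1}\big(\Pi(s_1)\phi(s_2)\omega\big)+\partial_{s_2}\big(\Pi(s_2)\phi(s_1)\omega\big)\Big)\\
&=\phi(s_2)k(s_1)+\phi(s_1)k(s_2)+\frac32\,\frac{\Pi(s_1)\phi(s_2)-\Pi(s_2)\phi(s_1)}{s_1-s_2},
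\end{align*}
where $k(s)=\frac s2+\frac34(\ell+r)-\frac34(\phi_\ell(s)+\phi_r(s))$. We have $\langle\dv[\phi]\rangle=0$. For $\phi=1$, $\phi=s$ and $\phi=\phi_y$, the last quotient equals respectively
$$
-e_1,\qquad-1-e_2,\qquad\phi_y(s_1)\phi_y(s_2)-yS_y-T_y-\Pi(y).
$$
Therefore
\begin{align*}
\dv[1]&=-e_1+\tfrac32(\ell+r)-\tfrac34(S_\ell+S_r),\\
\dv[s]&=-\tfrac12e_2-\tfrac32+\tfrac34(\ell+r)e_1-\tfrac34(T_\ell+T_r),\\
\dv[\phi_\ell-\phi_r]&=T_r-T_\ell+\tfrac34(r-\ell)(S_\ell+S_r)-\tfrac32(r^2-\ell^2).
\end{align*}
The first line and \eqref{eq:dlog} give \eqref{eq:C}. Next let $I_y=3T_y+3-3ye_1+e_2$. Then
$$
I_\ell+I_r=-4\dv[s],\qquad I_\ell-I_r=-3\dv[\phi_\ell-\phi_r]-3(r-\ell)\dv[1],
$$
so $\langle I_\ell\rangle=\langle I_r\rangle=0$. Using \eqref{eq:dlog} and $(y-e_1)S_y=-2\Pi(y)-T_y$, we find
$$
\Pi(y)(\partial_yN)(y)+\tfrac34\Pi(y)m+\tfrac14Q(y)=-\tfrac14\langle I_y\rangle=0,
$$
which is \eqref{eq:B}.

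\medbreak\noindent\emph{The equation for $G$.}
Let $j(\xi)$ be any local primitive of $(\xi(1-\xi))^{-2/3}$, so that $\partial_wj=(d-b)^{1/3}\Pi^{-2/3}$. Here $\Pi$ and $R$ are evaluated at $w$, which may be complex. We have
$$
\frac32\partial_w^2j=-\frac{\Pi'}\Pi\partial_wj,\qquad\sum_{y\in\{b,d\}}\frac2{y-w}\partial_yj=2\frac{\Pi'}\Pi\partial_wj.
$$
Since $\cL(jF)=F\cL j+3\,\partial_wj\,\partial_wF$, it follows that
\begin{equation}\label{eq:rat}
\cL(jF+3N)=\frac{3Q'}\Pi-\frac{3QR'}{2\Pi R}-\frac{9mR'}{2R}+\sum_{y\in\{b,\ell,r,d\}}\frac{6\,\partial_yN}{y-w}.
\end{equation}
The right-hand side does not depend on the choice of $j$. It is rational in $w$, with at most simple poles at $b,\ell,r,d$. By \eqref{eq:B} and affine covariance, the residues at $\ell$ and $r$ vanish.

Now choose the primitive that vanishes at infinity. Then $(\xi(1-\xi))^{-1/3}j(\xi)$ is holomorphic at infinity and equals $3/(\xi-\frac12)+O(\xi^{-3})$. Hence
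$$
jF=\frac{3Q}{w-(b+d)/2}+O(w^{-1})=-3N+O(w^{-1}).
$$
So $\Phi=jF+3N$ is holomorphic and $O(w^{-1})$ at infinity. It is translation invariant, so
$$
\sum_y\frac2{y-w}\partial_y\Phi=\frac2w\partial_w\Phi+O(w^{-3})=O(w^{-3}).
$$
The other terms of $\cL\Phi$ are also $O(w^{-3})$. A rational function with at most two simple poles which is $O(w^{-3})$ at infinity vanishes identically. Thus \eqref{eq:rat} is zero, and the choice $j=B_1J_1$ gives $\cL G=0$.
\end{proof}

\subsection{Regularity up to the boundary}

\begin{lem}\label{lem:holder}
Let $(b,d)=(-1,1)$. On the simplex $-1<\ell<w<r<1$, with gradients taken in $(\ell,w,r)$,
\begin{equation}\label{eq:grad}
m+(r-\ell)|\nabla m|+|\nabla N|+|\nabla Q|\le K(r-\ell)^{-1/2}.
\end{equation}
On the closed simplex, $N$ and $Q$ extend to $\frac12$-H\"older functions, while $F$ and $G$ extend to $\frac16$-H\"older functions. Moreover $0\le Q\le K\Pi(w)^{1/2}$ and $0\le F\le K\Pi(w)^{1/6}$.
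\end{lem}

\begin{proof}
In \eqref{eq:beta}, bound $(s_2-s_1)^{3/2}$ by $\sqrt2\,(r-s_1)^{3/2}+\sqrt2\,(s_2-\ell)^{3/2}$. We have
$$
(r-s_1)^{3/4}(d-s_1)^{-1/2}\le(r-b)^{1/4},\qquad s_2-b\ge r-b,
$$
so the first term contributes at most $K(d-\ell)^{1/4}(s_2-\ell)^{-3/4}$ to $\theta$. Euler's integral gives $\mathbb E(1-zx_2)^{-3/4}=(1-z)^{-1/2}$. Taking $z=(d-r)/(d-\ell)$ yields
$$
\mathbb E(s_2-\ell)^{-3/4}=(d-\ell)^{-1/4}(r-\ell)^{-1/2}.
$$
The second term is symmetric, and so $m\le K(r-\ell)^{-1/2}$.

Let $y\in\{\ell,r\}$. For fixed $x_1,x_2$ we have $|\partial_y\theta|\le K\theta/(r-\ell)$. Thus $\partial_ym=\partial_yN'$ and $\partial_yQ'$ are bounded by $Km/(r-\ell)$ for $w\in[\ell,r]$. On this interval we also have $|N'|+|Q'|\le Km$ and $0\le Q(w)\le\Pi(w)m$. By \eqref{eq:A} and \eqref{eq:B}, the functions $\partial_yQ$ and $\partial_yN$ are bounded by $Km$ at $w=y$. Integrating in $w$ extends this bound to all of $[\ell,r]$, which proves \eqref{eq:grad}.

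The simplex is bounded and convex, and the distance to its boundary is at most $r-\ell$. Hence \eqref{eq:grad} implies that $N$ and $Q$ are $\frac12$-H\"older. The bound $Q\le\Pi(w)m$ and continuity show that $Q=0$ when $w=\pm1$. Therefore $Q\le K\Pi(w)^{1/2}$ and $F\le K\Pi(w)^{1/6}$.

Consider two points at distance $h$. If $\Pi(w)\le4h$ at one of them, both values of $F$ are at most $Kh^{1/6}$. Otherwise these values differ by at most $K(h^{1/2}\Pi^{-1/3}+h\Pi^{-5/6})\le Kh^{1/6}$. The claim on $G$ follows, since $J_1$ is $\frac13$-H\"older.
\end{proof}

By homogeneity, $F$ and $G$ extend continuously to $\mathcal X$, with value $0$ when $b=d$.

\begin{lem}\label{lem:diag}
The integral \eqref{eq:f} converges for all $\lambda\le1$. At the point $(0,\lambda,\lambda,\lambda,1)$, we have $Q=u^{4/3}f'(\lambda)$ and $F=uf'(\lambda)$.
\end{lem}

\begin{proof}
Take $(\ell,w,r)=(\lambda-\varepsilon,\lambda,\lambda+\varepsilon)$ and let $\varepsilon\to0$ in the integral defining $Q$. The integrands are uniformly integrable near $s_i=\lambda$, because
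$$
\int_\varepsilon^hx(x^2-\varepsilon^2)^{-3/4}\dd x\le2\sqrt h.
$$
The limit is $Cu^{1/2}$ times the inner double integral of \eqref{eq:f} at $x=\lambda$. By Lemma~\ref{lem:holder}, this double integral is bounded.
\end{proof}

\subsection{An inclusion--exclusion formula}

For a function $\Phi$ on $\mathcal X$, write $\Phi[b',d']=\Phi(b',\ell,w,r,d')$. Define
\begin{align}
D&=F[\ell,r]=B_2^{-1}(r-\ell)^{-1/3}\big((w-\ell)(r-w)\big)^{2/3},\label{eq:D}\\
H&=G[b,d]-G[\ell,d]-G[b,r]+G[\ell,r]+F[b,r]-D.\label{eq:H}
\end{align}
The formula for $D$ holds because $\theta=1$ in \eqref{eq:beta} when $b=\ell$ and $d=r$. Both functions are continuous on $\mathcal X$. We will use $H+D$ when the explorer last touched the boundary on its left, and $H$ when it last touched it on its right.

\begin{prop}\label{prop:H}
Let $\alpha_1=(\ell-b)/(d-b)$ and $\alpha_2=(d-r)/(d-b)$.
\begin{enumerate}
\item In the interior of $\mathcal X$, we have $\cL D=\cL H=0$.
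\item Consider a point of $\mathcal X$ with $b<\ell<r<d$. Near this point, $F$ has an analytic extension. So does $H+D$ if $w<r$, and so does $H$ if $w>\ell$.
\item On $\mathcal X\cap\{b<d\}$,
$$
|F-D|+|H|\le K(d-b)\min\{\alpha_1+\alpha_2,\ \xi(1-\xi)\}^{1/6}.
$$
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $\ell<w<r$, then $F$ and $G$ are analytic up to $b=\ell$ and $d=r$, so their equations persist there. When $b=\ell$, the derivatives $\partial_b$ and $\partial_\ell$ have the same coefficient in $\cL$, and likewise when $d=r$. By the chain rule, $\cL$ annihilates each term of \eqref{eq:H}.

(2) The function $\xi^{-1/3}J_1(\xi)$ is analytic at $0$, and $(1-\xi)^{-1/3}(J_1(\xi)-1)$ is analytic at $1$. So near points of $\mathcal X$ with $\ell<r$, the function $F$ is analytic if $b<w<d$, the function $G$ if $w<d$, and $G-F$ if $w>b$. The claim for $H+D$ can now be read from \eqref{eq:H}. For $H$, write
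$$
H=G[b,d]-G[\ell,d]-(G-F)[b,r]+(G-F)[\ell,r].
$$

(3) Let $\Phi\in\{F,G\}$ and $d'\in\{r,d\}$. Replacing $b$ by $\ell$ moves the relative positions of $\ell,w,r$ in $[b,d']$ by at most $(\ell-b)/(d'-b)$. By Lemma~\ref{lem:holder} and homogeneity,
$$
|\Phi[b,d']-\Phi[\ell,d']|\le K(d'-b)^{5/6}(\ell-b)^{1/6}\le K(d-b)\alpha_1^{1/6}.
$$
The symmetric bound holds with $\alpha_2$. Hence the alternating sum of the four terms $G$ in \eqref{eq:H} is bounded by $K(d-b)\min\{\alpha_1,\alpha_2\}^{1/6}$. This is enough, because $\alpha_1\le\xi$ and $\alpha_2\le1-\xi$.

Similarly, $|F-D|$ and $|F[b,r]-D|$ are at most $K(d-b)(\alpha_1+\alpha_2)^{1/6}$. Finally, Lemma~\ref{lem:holder} bounds each of $F$, $F[b,r]$ and $D$ by $K(d-b)^{2/3}\Pi(w)^{1/6}$, which equals $K(d-b)(\xi(1-\xi))^{1/6}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:exit} (Exit law of the explorer)}\label{sec:exit}

We work in $\mathbb H$ with $a=0$, $c=\infty$, $b=-\lambda$ and $d=1-\lambda$. By Theorem~\ref{thm:sle}, almost surely $0<\tau'<\tau<\infty$, $\gamma_\tau\notin\{b,d\}$ and $\gamma_{\tau'}\ne0$. There are three steps.
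\begin{enumerate}
\item We attach two martingales to each point $x>d$.
\item We integrate them over $x$ and find their limits at time $\tau$.
\item We compute the initial value of the second martingale.
\end{enumerate}

\subsection{Step 1: the martingales}

For $x>d$ and $t<\tau$, let $\mathbf x_t(x)=(\tilde b,\tilde\ell,\tilde w,\tilde r,\tilde d)\in\mathcal X$ be the image of $(g_t(b),O^L_t,U_t,O^R_t,g_t(d))$ under the M\"obius map
$$
y\longmapsto\frac{g_t'(x)}{g_t(x)-y}.
$$
Let $\chi_t=1$ if the last real point visited by $\gamma[0,t]$ is negative, and $\chi_t=0$ otherwise. Set
$$
M_t(x)=F(\mathbf x_t(x)),\qquad M^L_t(x)=(H+\chi_tD)(\mathbf x_t(x)).
$$
Let $\tau_k$ be the minimum of $k$ and of the first time at which $U_t-g_t(b)$ or $g_t(d)-U_t$ is at most $1/k$. Then $\tau_k<\tau$ and $\tau_k\uparrow\tau$.

\begin{lem}\label{lem:mart}
For every $x>d$ and every $k$, the processes $M(x)$ and $M^L(x)$ stopped at $\tau_k$ are bounded continuous martingales.
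\end{lem}

\begin{proof}
Up to time $\tau_k$, the Loewner equation gives $g_t'(x)\le1$ and $g_t(x)-g_t(d)\ge(x-d)e^{-2k^3}$. So $\mathbf x_t(x)$ stays in a compact set, and both processes are bounded. They are continuous, also at $t=0$, because $D$ vanishes when $w\in\{\ell,r\}$ and $\chi$ changes only at such times.

The next computation is an instance of the coordinate changes of \cite{SW}. Let $\Delta=g_t(x)-U_t$ and $v=g_t'(x)/\Delta^2$. It\^o's formula gives
\begin{align*}
\dd\tilde y&=\frac{2v^2}{\tilde y-\tilde w}\dd t+\frac{2v}\Delta\dd t\qquad\text{for }y\in\{b,\ell,r,d\},\\
\dd\tilde w&=\sqrt3\,v\,\dd W_t-\frac32\Big(\frac{v^2}{\tilde w-\tilde\ell}+\frac{v^2}{\tilde w-\tilde r}\Big)\dd t+\frac{2v}\Delta\dd t.
\end{align*}
The last drift term is common to the five coordinates. So if $\Phi$ is translation invariant, then $\Phi(\mathbf x_t(x))$ has drift $v^2\cL\Phi\,\dd t$ as long as $\mathbf x_t(x)$ stays in an open subset of $\mathbb R^5$ on which $\Phi$ is smooth. The times at which $\tilde w\in\{\tilde\ell,\tilde r\}$ have measure zero and do not contribute.

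For $0<t<\tau$ we have $\tilde b<\tilde\ell<\tilde r<\tilde d$. In particular, $\chi$ has finitely many jumps in each compact subinterval of $(0,\tau)$, and these occur at stopping times. Moreover $\tilde w<\tilde r$ when $\chi_t=1$, and $\tilde w>\tilde\ell$ when $\chi_t=0$. By Propositions~\ref{prop:pde} and~\ref{prop:H}, It\^o's formula applies between consecutive jumps and produces no drift. Both stopped processes are therefore martingales on $[t_0,\infty)$ for every $t_0>0$. We let $t_0\to0$ by bounded convergence.
\end{proof}

\subsection{Step 2: the values at the exit time}

\begin{lem}\label{lem:end}
For $t<\tau$, we have $\int_d^\infty(|M_t(x)|+|M^L_t(x)|)\,\dd x\le K$. Almost surely, as $t\uparrow\tau$,
$$
\int_d^\infty M_t(x)\,\dd x\to\mathbf 1_{\{\gamma_\tau>d\}},\qquad\int_d^\infty M^L_t(x)\,\dd x\to\mathbf 1_{\{\gamma_\tau>d,\ \gamma_{\tau'}<0\}}.
$$
\end{lem}

\begin{proof}
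For $y_1<y_2<y_3<y_4$, write
$$
[y_1,y_2;y_3,y_4]=\frac{(y_2-y_1)(y_4-y_3)}{(y_3-y_1)(y_4-y_2)}.
$$
This tends to $0$ when the extremal distance in $\mathbb H$ between $[y_1,y_2]$ and $[y_3,y_4]$ tends to infinity. Set
\begin{gather*}
z_1=[g_t(b),O^L_t;U_t,g_t(d)],\qquad z_2=[g_t(b),U_t;O^R_t,g_t(d)],\\
\zeta(x)=[O^L_t,U_t;O^R_t,g_t(x)].
\end{gather*}
We claim that, as $t\uparrow\tau$,
\begin{equation}\label{eq:cr}
z_1\to0,\qquad z_2\to0,\qquad\zeta(d)\to0,\qquad\zeta(\infty)\to\mathbf 1_{\{\gamma_\tau>d\}}.
\end{equation}
For $\tau'<t<\tau$, the arc $\gamma[t,\tau]$ is a crosscut of $g_t^{-1}(\mathbb H)$, and it shrinks to the point $\gamma_\tau$. Consider the preimages under $g_t$ of the two intervals defining $z_1$, $z_2$ or $\zeta(d)$. They lie on opposite sides of the crosscut, and one of them is a fixed real interval at positive distance from $\gamma_\tau$. Every path joining them thus crosses an annulus around $\gamma_\tau$ whose modulus tends to infinity. This proves the first three limits. The same argument applies to $\zeta(\infty)$ if $\gamma_\tau<b$, and to $1-\zeta(\infty)=[-\infty,O^L_t;U_t,O^R_t]$ if $\gamma_\tau>d$.

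Now fix $t$, and evaluate $\xi,\alpha_1,\alpha_2$ at $\mathbf x_t(x)$. The ratio $\xi/(1-\xi)$ is a constant multiple of $(g_t(x)-g_t(d))/(g_t(x)-g_t(b))$. So $\xi$ is increasing in $x$, and
\begin{equation}\label{eq:cv}
(\tilde d-\tilde b)\,\dd x=\frac{\dd\xi}{\xi(1-\xi)}.
\end{equation}
By M\"obius invariance of $z_1$ and $z_2$,
$$
\frac{\alpha_1}{1-\alpha_1}=z_1\frac\xi{1-\xi},\qquad\frac{\alpha_2}{1-\alpha_2}=z_2\frac{1-\xi}\xi.
$$
Proposition~\ref{prop:H}(3) therefore bounds $\int_d^\infty(|F-D|+|H|)(\mathbf x_t(x))\,\dd x$ by
$$
K\int_0^1\min\Big\{z_1\frac\xi{1-\xi}+z_2\frac{1-\xi}\xi,\ \xi(1-\xi)\Big\}^{1/6}\frac{\dd\xi}{\xi(1-\xi)}.
$$
This is at most an absolute constant. It tends to $0$ by \eqref{eq:cr} and dominated convergence.

It remains to treat $D$, which vanishes unless $O^L_t<U_t<O^R_t$. In that case $\zeta=(\tilde w-\tilde\ell)/(\tilde r-\tilde\ell)$ and, as in \eqref{eq:cv}, $(\tilde r-\tilde\ell)\,\dd x=\dd\zeta/(\zeta(1-\zeta))$. By \eqref{eq:D},
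$$
\int_d^\infty D(\mathbf x_t(x))\,\dd x=J_2(\zeta(\infty))-J_2(\zeta(d)).
$$
This lies in $[0,1]$ and tends to $\mathbf 1_{\{\gamma_\tau>d\}}$. Since $\chi_t=\mathbf 1_{\{\gamma_{\tau'}<0\}}$ for $\tau'\le t<\tau$, the lemma follows.
\end{proof}

Apply Lemma~\ref{lem:mart} at time $\tau_k$ and integrate over $x$. Lemma~\ref{lem:end} justifies Fubini's theorem and allows us to let $k\to\infty$. At time $0$, the variable $\xi$ runs over $(0,\lambda)$ as $x$ runs over $(d,\infty)$. Using \eqref{eq:cv} and homogeneity, we obtain
\begin{align}
\mathbb P(\gamma_\tau>d)&=\int_0^\lambda F(0,\xi,\xi,\xi,1)\frac{\dd\xi}{\xi(1-\xi)},\label{eq:res1}\\
\mathbb P(\gamma_\tau>d,\ \gamma_{\tau'}<0)&=\int_0^\lambda H(0,\xi,\xi,\xi,1)\frac{\dd\xi}{\xi(1-\xi)}.\label{eq:res2}
\end{align}
By Lemma~\ref{lem:diag}, \eqref{eq:res1} is the first formula of Theorem~\ref{thm:exit}. The law of the CDE is invariant under reflection in the imaginary axis, so $f(\lambda)+f(1-\lambda)=1$. In particular,
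\begin{equation}\label{eq:norm}
f(1)=1.
\end{equation}

\subsection{Step 3: the values at the starting time}

In this step $(b,d)=(-1,1)$, the starting point is $a=2\lambda-1$, and $\Pi=1-a^2=4u$. Let $q(a)$ and $n(a)$ be the values of $Q$ and $N$ at $\ell=w=r=a$. Primes on functions of $a$ are derivatives in $a$, while $f'$, $J_1'$ and $u'$ remain derivatives in $\lambda$. By Lemma~\ref{lem:diag} and homogeneity,
\begin{equation}\label{eq:q}
q=4u^{4/3}f'(\lambda).
\end{equation}

\begin{lem}\label{lem:sys}
The functions $q$ and $n$ are smooth on $(-1,1)$, and there is a smooth function $\hat m$ such that
\begin{equation}\label{eq:sys}
n'=-\frac{\hat m}2-\frac q{2\Pi},\qquad q'=\frac{n+a\hat m}2-\frac{aq}\Pi,\qquad\hat m'=\frac{n+a\hat m}\Pi.
\end{equation}
\end{lem}

\begin{proof}
Let $q_\varepsilon,n_\varepsilon,m_\varepsilon$ be the values of $Q,N,m$ at $(\ell,w,r)=(a-\varepsilon,a,a+\varepsilon)$. Set $\hat m_\varepsilon=m_\varepsilon+2\varepsilon\partial_\varepsilon m_\varepsilon$. Here $\partial_a=\partial_\ell+\partial_w+\partial_r$ and $\partial_\varepsilon=\partial_r-\partial_\ell$. Recall that $N'=m$, $Q'(a)=-n_\varepsilon-am_\varepsilon$ and $Q''=-2m$. Expanding the polynomials $\partial_yN$ and $\partial_yQ$ around $w=a$ gives
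\begin{align*}
n_\varepsilon'&=m_\varepsilon+(\partial_\ell N)(\ell)+(\partial_rN)(r)-\varepsilon\partial_\varepsilon m_\varepsilon,\\
q_\varepsilon'&=Q'(a)+(\partial_\ell Q)(\ell)+(\partial_rQ)(r)+\varepsilon\partial_\varepsilon(n_\varepsilon+am_\varepsilon)+O(\varepsilon^2|\nabla m|).
\end{align*}
By \eqref{eq:grad}, both $\varepsilon\partial_\varepsilon n_\varepsilon$ and $\varepsilon^2|\nabla m|$ are $O(\varepsilon^{1/2})$. Inserting \eqref{eq:A} and \eqref{eq:B}, and rewriting \eqref{eq:C}, we get
\begin{gather*}
n_\varepsilon'=-\frac{\hat m_\varepsilon}2-\frac q{2\Pi}+o(1),\qquad q_\varepsilon'=\frac{n+a\hat m_\varepsilon}2-\frac{aq}\Pi+o(1),\\
(\Pi-\varepsilon^2)\,m_\varepsilon'=n_\varepsilon+a\hat m_\varepsilon,
\end{gather*}
locally uniformly in $a$ as $\varepsilon\to0$.

Since $n_\varepsilon\to n$ locally uniformly, the first relation shows that $\hat m_\varepsilon$ converges to a distribution $\hat m$. The first two equations of \eqref{eq:sys} then hold in the sense of distributions.

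Let $\phi$ be a test function and $Y(\varepsilon)=\int m_\varepsilon'\phi$. By the third relation, $Y(\varepsilon)\to\int\phi\,(n+a\hat m)/\Pi$. On the other hand, $Y(\varepsilon)+2\varepsilon Y'(\varepsilon)\to\int\hat m'\phi$. So $\varepsilon Y'(\varepsilon)$ has a limit, which must be $0$ because $Y$ is bounded near $0$. This gives the third equation. Finally, distributional solutions of a linear system with smooth coefficients are smooth.
\end{proof}

Differentiating and using \eqref{eq:sys}, we see that
\begin{equation}\label{eq:first}
\Lambda=3\Pi\hat m-4an+2q
\end{equation}
is constant. Let $\nu=n+\Lambda a/4$. Eliminating $\hat m$ from the first equation of \eqref{eq:sys} gives
$$
(\Pi^{-1/3}\nu)'=\frac\Lambda{12}\Pi^{-1/3}-\frac16\Pi^{-4/3}q.
$$
The right-hand side is integrable on $(-1,1)$, since $q\le K\Pi^{1/2}$. Hence $\nu(\pm1)=0$. As $\nu$ is $\frac12$-H\"older, $\Pi^{-1/3}\nu$ tends to $0$ at both endpoints. Integrating and using \eqref{eq:q}, we get
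$$
3u^{-1/3}\nu=\tfrac12\Lambda B_2J_2(\lambda)-f(\lambda).
$$
At $\lambda=1$, \eqref{eq:norm} gives $\Lambda=2/B_2$. Therefore
\begin{equation}\label{eq:n}
n=\frac13u^{1/3}(J_2-f)+\frac{u'}{2B_2}.
\end{equation}

Let $\psi(\lambda)=G(0,\lambda,\lambda,\lambda,1)$. At this point $N=n/2$, so \eqref{eq:FG} and \eqref{eq:n} give
$$
\psi=uJ_1f'+\frac12uJ_1'\,(J_2-f)+\frac{3u'}{4B_1B_2}=\frac12uf_\pm'+\frac{3u'}{4B_1B_2}.
$$
In the last expression, the first term vanishes at $\lambda\in\{0,1\}$ and the second is affine. In \eqref{eq:H}, the terms $G[\ell,r]$, $F[b,r]$ and $D$ vanish when $\ell=w=r$. Hence
$$
H(0,\lambda,\lambda,\lambda,1)=\psi(\lambda)-(1-\lambda)\psi(0)-\lambda\psi(1)=\tfrac12uf_\pm'(\lambda).
$$
Together with \eqref{eq:res2}, this completes the proof of Theorem~\ref{thm:exit}.\qed

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:ode} (The crossing formula)}\label{sec:main}

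\subsection{Passage from the lattice}

Draw each vertex of $\Omega^\delta$ as a square of side $\delta$, and join minus squares that meet at a corner. The connected components of the two colors are then the clusters of plusses and the $\star$-clusters of minusses. They are separated by disjoint simple curves, which we call \emph{interfaces}. Contact with the sides of the rectangle is understood in this picture.

Let $\mathsf C^\pm$ be the event that some component of color $\pm$ touches $[ab]$ and $[cd]$. Let $\mathsf T^\pm$ be the event that some component of color $\pm$ touches $[ab]$, $[cd]$ and $[da]$. Thus $\mathsf C^+$ is the event $[ab]\leftrightsquigarrow[cd]$. By planar duality, $\mathsf C^-$ is the complement of $[bc]\leftrightsquigarrow[da]$.

\begin{prop}\label{prop:lattice}
As $\delta\to0$, for either sign,
$$
\mu^\delta(\mathsf C^\pm)\to f(\lambda),\qquad\mu^\delta(\mathsf T^\pm)\to f(\lambda)-\tfrac12f_\pm(\lambda).
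$$
Moreover, $\mu^\delta(\mathsf C^+\cap\mathsf C^-)\to f_\pm(\lambda)$.
\end{prop}

\begin{proof}
Stop the leftmost explorer from $a$ to $c$ when it reaches $[bc]\cup[cd]$. Away from the boundary, it follows interfaces. In the coupling of Theorem~\ref{thm:bdh}, the limit curve avoids $[bc]\cup[cd]$ before $\tau$, and avoids $\partial\Omega$ during $(\tau',\tau)$. Both $\tau'$ and $\tau$ are limits of discrete boundary times, and neither $\gamma_{\tau'}$ nor $\gamma_\tau$ is a corner. So for small $\delta$, the explorer stops away from the corners, on the side containing $\gamma_\tau$. Its previous boundary visit is on the side containing $\gamma_{\tau'}$. In what follows we ignore the event, of vanishing probability, that an explorer stops at a corner.

The spins on the left of the explorer since its last visit to $[ab]$ belong to one plus component, which touches $[ab]$. Those on its right since its last visit to $[da]$ belong to one minus component, which touches $[da]$. Both components touch the side on which the explorer stops.

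If that side is $[bc]$, the minus component rules out $\mathsf C^+$. If it is $[cd]$, then $\mathsf C^+$ occurs. In this case, $\mathsf T^+$ occurs when the previous boundary visit is on $[da]$, and $\mathsf T^-$ occurs when it is on $[ab]$. By planarity, $\mathsf T^+$ and $\mathsf T^-$ are disjoint. So $\mathsf T^+$ is exactly the event that the explorer stops on $[cd]$ with previous visit on $[da]$. Theorem~\ref{thm:exit} now gives the limits for the sign $+$. We have also seen that $\mathsf C^+\subset\mathsf T^+\cup\mathsf T^-$.

The rightmost explorer of $-\sigma$ follows the same interfaces, with minusses on its left. Since $-\sigma$ has the same law as $\sigma$, the argument applies with the signs exchanged. Hence $\mathsf C^+\cup\mathsf C^-$ is the disjoint union of $\mathsf T^+$ and $\mathsf T^-$, and
$$
\mu^\delta(\mathsf C^+\cap\mathsf C^-)\to2f-2\big(f-\tfrac12f_\pm\big)=f_\pm,
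$$
as claimed.
\end{proof}

Theorem~\ref{thm:main} is the statement about $\mathsf C^+$. Its version for $\star$-clusters is the statement about $\mathsf C^-$, after a global spin flip.

\subsection{The ordinary differential equations}

\begin{proof}[Proof of Theorem~\ref{thm:ode}]
We keep the notation of Step 3. Eliminating $\hat m$ between \eqref{eq:first} and the second equation of \eqref{eq:sys} gives
$$
(3+a^2)n+\Lambda a=6\Pi q'+8aq=6\Pi^{5/3}(\Pi^{-2/3}q)'.
$$
By \eqref{eq:q}, the right-hand side is $\frac43u^{1/3}(36u^2f''+24uu'f')$. We have $3+a^2=4(1-u)$ and $a=-u'$. So by \eqref{eq:n} and \eqref{eq:P}, the left-hand side is
$$
\frac43u^{1/3}(1-u)(J_2-f)-\frac{2uu'}{B_2}=\frac43u^{1/3}(1-u)(P-f).
$$
This proves \eqref{eq:ode}.

Next, let $p=n+a\hat m$. The system \eqref{eq:sys} becomes
$$
p=2q'+\frac{2aq}\Pi,\qquad\hat m=2p'+\frac{q-2ap}\Pi,\qquad\hat m'=\frac p\Pi.
$$
The first two relations give $\hat m=4q''+(4\Pi^{-2}+\Pi^{-1})q$. The third then gives
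$$
4\Pi^3q'''+\Pi(4-\Pi)q'+16aq=0.
$$
By \eqref{eq:q}, this says that $E=0$, where
$$
E=u^3f^{(4)}+4u^2u'f'''+\tfrac1{12}u(19-163u)f''-\tfrac1{54}u'(25+98u)f'.
$$
Expanding with $(u')^2=1-4u$ and $u''=-2$ shows that the left-hand side of \eqref{eq:LS} equals $u^2E''-\frac34(1-u)E$. This proves \eqref{eq:LS}.

Finally, let $\mathcal K(\lambda)={}_2F_1(\frac12,\frac12;1;\lambda)$. The substitution $f=u^{1/6}y$ turns the homogeneous version of \eqref{eq:ode} into $uy''+u'y'-y/4=0$. Its solutions are spanned by $\mathcal K(\lambda)$ and $\mathcal K(1-\lambda)$.

The right-hand side of \eqref{eq:ode} is $\lambda^{5/3}$ times a function holomorphic near $0$, with value $27/(10B_2)$ at $0$. The indicial polynomial at $0$ is $(6k-1)^2$. The Frobenius method thus provides a solution $\lambda^{5/3}\varphi(\lambda)$ with $\varphi(0)=1/(30B_2)$.

As $x\to0$, the inner double integral in \eqref{eq:f} tends to $\pi\cdot\frac\pi2$, as one sees from $t-x\le t-s\le t$. Hence $f\sim3\pi^2C\lambda^{1/6}$. This excludes $\mathcal K(1-\lambda)$, which diverges logarithmically, and fixes the coefficient of $\mathcal K(\lambda)$. We obtain \eqref{eq:exp}.
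\end{proof}

\section{Proof of Theorem~\ref{thm:watts} (Double crossings and number of clusters)}\label{sec:watts}

The event in \eqref{eq:watts} is $\mathsf C^+\setminus\mathsf C^-$, so \eqref{eq:watts} follows from Proposition~\ref{prop:lattice}. To prove \eqref{eq:number}, let $\mathcal I$ be the number of interfaces with one end on $[ab]$ and the other on $[cd]$. Note that $\{\mathcal I\ge1\}=\mathsf C^+\cap\mathsf C^-$.

\begin{lem}\label{lem:arcs}
As $\delta\to0$, we have $\mu^\delta(\mathcal I)\to\frac{\sqrt3}{4\pi}\ln\frac1{1-\lambda}$.
\end{lem}

\begin{proof}
Order these interfaces starting from $[da]$, which we think of as the bottom side. Fix a path $\Gamma$. Consider the event that the $k$-th interface is $\Gamma$ and has plusses above it. This event depends on the spins below $\Gamma$. Above $\Gamma$, it only requires that $\sigma=+$ on a certain set $S$, which contains all the squares above $\Gamma$ having a side on $\Gamma$.

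A further interface requires a minus crossing above $\Gamma$. By the Markov property and the FKG inequality, its conditional probability is at most
$$
\mu^\delta(\mathsf C^-\mid\sigma=+\text{ on }S)\le\mu^\delta(\mathsf C^-).
$$
The same holds with the colors exchanged. Summing over $k$, we get
\begin{equation}\label{eq:geo}
\mu^\delta(\mathcal I\ge1)\le\mu^\delta(\mathcal I)\le\frac{\mu^\delta(\mathcal I\ge1)}{1-\max\{\mu^\delta(\mathsf C^+),\mu^\delta(\mathsf C^-)\}}.
\end{equation}

Now cut $[ab]$ and $[cd]$ into finitely many small arcs. Each pair of arcs, one on each side, defines a topological rectangle with some cross-ratio $\lambda_{ij}$, and $\mathcal I$ is the sum of the corresponding counts. An interface ending at a division point is assigned to one of the two adjacent arcs. This choice does not affect the limits of Proposition~\ref{prop:lattice}, by monotonicity in the arcs and continuity of $f$ and $f_\pm$. Applying \eqref{eq:geo} to each pair gives
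\begin{equation}\label{eq:sand}
\sum_{i,j}f_\pm(\lambda_{ij})\le\liminf_{\delta\to0}\mu^\delta(\mathcal I)\le\limsup_{\delta\to0}\mu^\delta(\mathcal I)\le\sum_{i,j}\frac{f_\pm(\lambda_{ij})}{1-f(\lambda_{ij})}.
\end{equation}

By \eqref{eq:exp}, the terms of order $\lambda^{-1/2}$ cancel in $2J_1f'-fJ_1'$, which is therefore $O(\lambda^{1/2})$ as $\lambda\to0$. Also $J_2J_1'\to3/(2B_1B_2)=\sqrt3/(4\pi)$. Hence
$$
f_\pm(\lambda)\sim\frac{\sqrt3}{4\pi}\ln\frac1{1-\lambda}\qquad\text{as }\lambda\to0.
$$
In half-plane coordinates, $\ln\frac1{1-\lambda}=\int_{[ab]}\int_{[cd]}(x-y)^{-2}\dd x\,\dd y$. This quantity is thus the sum of the $\ln\frac1{1-\lambda_{ij}}$. As the subdivision is refined, $\max\lambda_{ij}\to0$, and both ends of \eqref{eq:sand} converge to the announced limit.
\end{proof}

Each cluster counted by $\mathcal N$ either touches $[da]$, or has on its boundary exactly one interface from $[ab]$ to $[cd]$ separating it from $[da]$. The same holds with $[bc]$ in place of $[da]$. Conversely, each interface counted by $\mathcal I$ borders exactly one such cluster. Therefore
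$$
2\mathcal N=\mathcal I+\mathbf 1_{\mathsf T^+}+\mathbf 1_{\widetilde{\mathsf T}^+},
$$
where $\widetilde{\mathsf T}^+$ is the event $\mathsf T^+$ for the rectangle $(\Omega,c,d,a,b)$. That rectangle also has cross-ratio $\lambda$. Taking expectations, Proposition~\ref{prop:lattice} and Lemma~\ref{lem:arcs} give \eqref{eq:number}.\qed

\end{document}
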